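# Open r-spin theory in all genera and the Gelfand–Dickey wave function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buryak, Clader and Tessler conjectured that open $r$-spin intersection numbers have a geometric definition in every genus, and that their generating series is the logarithm of the Gelfand–Dickey wave function. For general $r$ this was known only in genus $0$ and $1$. We give an algebro-geometric definition in all genera and prove the conjectured formula for it. A boundary circle with $k$ marked points is replaced by a pole of order $k+1$ of a differential with an $r$-th root. We also compute the contribution of each topological type of bordered surface, and we extend the open–closed correspondence to all genera.

## 1. Introduction

### 1.1. The conjecture and previous results

Fix $r\ge2$ and put $x=T_1$. Let $L=\partial_x^r+\sum_{i\le r-2}f_i\partial_x^i$ and $\Phi$ be determined by
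$$\partial_{T_A}L=\varepsilon^{A-1}[(L^{A/r})_+,L],\qquad \partial_{T_A}\Phi=\varepsilon^{A-1}(L^{A/r})_+\Phi ,$$
with $L=\partial_x^r+\varepsilon^{-r}rx$ and $\Phi=1$ at $T_{\ge2}=0$. Write $\log\Phi=\sum_g\varepsilon^{g-1}\phi_g$.

Each $A\ge1$ is uniquely $A=a+1+rd$ with $0\le a\le r-1$. Put $A!_r=\prod_{i=0}^d(a+1+ri)$ and
$$\widetilde\phi_g(t,s)=(-r)^{\frac{g-1}2}\phi_g\quad\text{evaluated at}\quad T_A=\frac{(-r)^{d+\frac12-\frac{3A}{2(r+1)}}}{A!_r}\,(t^a_d-r\delta_{A,r}s).\tag{1}$$
This is the composite of the substitutions used in [BCT].

A surface with $h$ handles and $m\ge1$ boundary circles has genus $g=2h+m-1$, the genus of its double.

**Conjecture** ([BCT, Conjecture 1], [BCT3]). *For every $g\ge1$ there is a geometric construction of open $r$-spin intersection numbers, generalizing the genus-zero construction, whose generating series is $\widetilde\phi_g$.*

The best previous results are the following.

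* In genus $0$, Buryak, Clader and Tessler [BCT] defined the numbers. They proved that the generating series is $\widetilde\phi_0(t,s)-\widetilde\phi_0(t,0)$.
* In genus $1$, Tessler and Zhao [TZ] defined the numbers and proved the conjecture.
* For $r=2$ with all interior twists zero, the conjecture holds in all genera, by work of Pandharipande, Solomon, Tessler and Buryak [PST, Te, BT, Bu].

For $r\ge3$ and $g\ge2$ no definition was known; see [TZ] and [GKT, Conjecture 5.11]. The main obstacle was the lack of a virtual class.

### 1.2. Results

Take twists $a=(a_1,\dots,a_n)$ with $0\le a_i\le r-1$, and integers $k=(k_1,\dots,k_m)$ with $k_j\ge0$. Put
$$\chi=2h-2+n+m,\qquad |k|=\textstyle\sum_j k_j .$$

In §2 we construct a proper Deligne–Mumford stack $\overline{\mathcal R}_h(a;k)$ with a virtual class. It compactifies the space of $r$-th roots of differentials on genus $h$ curves with poles of orders $k_j+1$. Removing half-planes around the poles gives graded $r$-spin surfaces in the sense of [BCT], with $k_j$ marked points on the $j$-th boundary circle (Proposition 3). A circle with $k_j=0$ is represented by a point of twist $-1$.

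At the $i$-th interior marking there are two classes: the cotangent class $\psi_i$, and the first Chern class $\xi_i$ of the root bundle. Define
$$\Big\langle\prod_i\tau^{a_i}_{d_i}\,\Big|\,k\Big\rangle_h=(-1)^{\chi+\sum d_i}\int_{[\overline{\mathcal R}_h(a;k)]^{\rm vir}}\prod_i\psi_i^{d_i}\prod_{a_i=r-1}\xi_i .\tag{2}$$
We set this to zero if $\chi+|k|\le0$. For $m\ge 1$ put
$$F_{h,m}(t,s)=\sum_{n,a,d,k}\frac{s^{|k|}}{n!\,m!}\Big\langle\prod_i\tau^{a_i}_{d_i}\,\Big|\,k\Big\rangle_h\prod_i t^{a_i}_{d_i},\qquad F_g=\sum_{\substack{2h+m-1=g\\ m\ge1}}F_{h,m}.$$
The open intersection numbers $\langle\prod\tau^{a_i}_{d_i}\sigma^\ell\rangle_g$ are the derivatives of $F_g$ at the origin, with $\sigma$ standing for $\partial_s$.

**Theorem A.** *For all $r\ge2$ and $g\ge0$ we have $F_g=\widetilde\phi_g$.*

Consequently our numbers equal those of [BCT] for disks with at least one boundary marking, and those of [TZ] in genus one. For $r=2$ they recover the known numbers in all genera, in the normalization of [BCT3]. Disks without boundary markings count as zero in [BCT]. Here they contribute $-1/r$ times the closed extended potential of [BCT0].

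Theorem A follows from a formula for all the integrals (2). For $A\ge0$, at a marking of twist $\equiv A-1 \pmod r$, put
$$\gamma_A=\prod_{0\le b<A,\ b\equiv A\ (r)}\Big(\xi+\frac br\psi\Big).$$
Summing over $n+m\ge1$ and $\chi+|k|>0$, define
$$\mathcal Z=\exp\sum\frac{\hbar^{\chi}}{n!\,m!}\sum_{A_i\ge1,\ k_j\ge0}\ \prod_ip_{A_i}\prod_jq_{k_j}\int_{[\overline{\mathcal R}_h(a;k)]^{\rm vir}}\prod_i\gamma_{A_i}.\tag{3}$$
For a function $V$, define the formal Laplace expansion
$$(G_Vf)(z)=\Big[\exp\Big(-\frac{\hbar\,\partial_y^2}{2V''(z)}\Big)\Big(f(z+y)\,e^{\frac1\hbar\sum_{j\ge3}V^{(j)}(z)y^j/j!}\Big)\Big]_{y=0}.$$
Let $G=G_V$ for $V=z^{r+1}/(r+1)$.

**Theorem B.** *For every $M\ge1$, the substitution $p_A=-\sum_{i=1}^Mz_i^{-A}$ gives*
$$\mathcal Z=e^{\frac{q_{r+1}}{(r+1)\hbar}}\ \frac{\det\big(f_j(z_i)\big)_{i,j\le M}}{\det\big(z_i^{j-1}\big)_{i,j\le M}},\qquad f_j=z^{-q_0}\,G\Big[z^{q_0+j-1}e^{-\sum_{k\ge1}q_kz^{-k}/k}\Big].$$

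This determines the numbers for each $h$, $m$ and $k_1,\dots,k_m$ separately. For $q_{\ge1}=0$ the right side is the generalized Kontsevich–Penner model. Its relation to open $r$-spin theory was anticipated in [Al]; for $r=2$ see [ABT, Wa].

Our last result extends the open–closed correspondence of [BCT] from disks to every topological type.

**Theorem C.** *For all $h\ge0$ and $m\ge1$,*
$$F_{h,m}(t,s)=F_{h,m}(t,0)\big|_{t^{r-1}_0\mapsto t^{r-1}_0-rs}.$$

### 1.3. Scope and sources

The conjecture does not prescribe the construction. Ours defines open invariants through a closed moduli space with tangency conditions, as Li and Song did in Gromov–Witten theory [LS]. We do not extend the canonical multisections of [BCT] to higher genus. The agreement with the earlier constructions is proved for numbers, not for cycles.

Besides standard foundations, the proof uses one deep input: Zvonkine's formula, proved in [DKPS] and stated in §4. We also borrow several ideas.

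* Compactifying a spin field by letting it take the value $\infty$ is due to Chen, Janda, Ruan and Sauvaget [CJRS, CJR], who use logarithmic structures. We use a root of large order instead, as in [ACW].
* We exploit polynomiality in the equivariant parameter, as in [JPPZ].
* Re-expanding a determinantal identity at another point of a spectral curve is in the spirit of [ABDKS].

A genus-zero relation between $r$-spin numbers and real meromorphic differentials appears in [BTa].

## 2. The moduli space

We work over $\mathbb C$. Curves are connected and have at least one marking, and $\omega_{\log}=\omega_C(\text{markings})$.

### 2.1. Definition

For a prestable curve $C$, let $P_C\to C$ be the $\mathbb P^1$-bundle obtained by adding a section at infinity to $\omega_{\log}$. A *field* is a section $\eta$ of $P_C$. On each component it is a meromorphic differential or is identically $\infty$. Zeros and poles of a field are measured in $\omega_{\log}$.

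For a component $E$ put
$$\chi_E=\deg\omega_{\log}|_E\ge-1,\qquad d_E=\deg\eta^*\mathcal O(\infty)|_E .$$
If $\eta|_E\equiv\infty$ then $d_E=-\chi_E$. Otherwise $d_E$ is the total order of the poles on $E$. The field is *stable* if $3\chi_E+2d_E>0$ for all $E$.

Components with $\chi_E>0$ always satisfy this inequality. Inspecting the cases $\chi_E=0,-1$ shows that $E$ violates it exactly in the following situation.

> **(U)** $E\cong\mathbb P^1$ has a coordinate $w$ for which its special points lie in $\{0,\infty\}$. Either $\eta|_E=c\,dw/w$ with $c\in\mathbb C\cup\{\infty\}$, or $\eta|_E=c\,dw$ and $\infty$ is the only special point.

On such a component the field omits one of the values $0,\infty$. These are also the only components with infinitely many automorphisms.

Fix $h,a,k$ with $\chi+|k|>0$, and an integer $\rho>2(\chi+|k|)$. Let $\mathcal P_C$ be obtained from $P_C$ by taking the $r$-th root along the zero section and the $\rho$-th root along the infinity section.

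A lift of $\eta$ to a map $f:\mathcal C\to\mathcal P_C$ from a twisted curve amounts to line bundles with sections $(L_0,u)$ and $(L_\infty,v)$, without common zeros, together with
$$L_0^{r}\otimes L_\infty^{-\rho}\cong\omega_{\log},\qquad \eta=u^r/v^\rho .$$

**Definition.** $\overline{\mathcal R}_h(a;k)$ parametrizes the following data.

* A stable field of genus $h$ with markings $\mathsf x_1,\dots,\mathsf x_n,\mathsf y_1,\dots,\mathsf y_m$ and $\sum_Ed_E=|k|$.
* A representable lift $f$ from a balanced twisted curve, such that $(L_0,L_\infty)$ has ages $(\frac{a_i+1}r\bmod1,\,0)$ at $\mathsf x_i$ and $(0,\frac{k_j}\rho)$ at $\mathsf y_j$.

The marking gerbes are not trivialized. The stack depends on $\rho$, but the proof of Theorem B shows that the integrals do not.

**Lemma 1.** *At a point of $\overline{\mathcal R}_h(a;k)$, let $C_\infty$ be the union of the components on which $\eta\equiv\infty$. The total order $d$ of the poles on the other components satisfies*
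$$d=|k|+\deg\omega_{\log}|_{C_\infty}\le2(\chi+|k|)<\rho .$$
*All these poles lie at special points.*

*Proof.* The equality restates $\sum d_E=|k|$. It gives $d=|k|+\chi-\sum_{E\not\subset C_\infty}\chi_E$. Stability gives $-\chi_E\le d_E/2$ for these $E$, so $d\le|k|+\chi+d/2$. A pole at a non-special point would have order divisible by $\rho$. ∎

### 2.2. Properness

**Proposition 2.** *$\overline{\mathcal R}_h(a;k)$ is a proper Deligne–Mumford stack.*

*Proof.* Let $\mathcal Q$ be the stack of stable fields with the given genus, markings and degree. A stable field has at most $3\chi+2|k|$ components, so the $\chi_E$ and $d_E$ are bounded. It also has finitely many automorphisms. Hence $\mathcal Q$ is Deligne–Mumford of finite type.

The map from twisted stable maps to stable maps to the coarse space is proper, quasi-finite and of Deligne–Mumford type [AV, Theorem 1.4.1]. Applying this to $\mathcal P_C\to P_C$, locally on $\mathcal Q$, shows that $\overline{\mathcal R}_h(a;k)\to\mathcal Q$ has the same properties.

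By Lemma 1 it now suffices to prove the following. Let $R$ be a discrete valuation ring with fraction field $K$. *A stable field over $K$ whose isolated poles lie at special points has a unique stable extension over $R$, after a finite base change.*

The residue trivializes $\omega_{\log}$ along markings, so a field has values in $\mathbb P^1$ there. Matching these values at a node is a closed condition. We may therefore normalize and assume that $C_K$ is smooth. If $\eta\equiv0$ or $\eta\equiv\infty$, the claim is Deligne–Mumford stable reduction. So assume that $\eta$ is a nonzero differential, holomorphic away from the markings.

*Existence.* Temporarily mark the set $Z$ of unmarked zeros of $\eta$, and choose a regular prestable model. View $\eta$ as a rational section of $\omega_{\log}(Z)$. Its divisor is supported on the normal crossings divisor formed by the special fibre and the marked sections.

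Where the zero and polar divisors meet, $\eta$ is a unit times $w_1^{\alpha}w_2^{-\alpha'}$ in local coordinates. A weighted blow-up separates the two divisors. After base change and normalization the model is again prestable, and $\omega_{\log}(Z)$ pulls back under these operations. Since $\eta$ vanishes along $Z$, it remains a field when $Z$ is forgotten.

Suppose the special fibre has a component $E$ of type (U). It is not the whole fibre, because $\sum_E(3\chi_E+2d_E)>0$. Contract it to a point. Since $\eta|_E$ omits $0$ or $\infty$, either the zero divisor or the polar divisor of $\eta$ misses that point. The contracted surface is normal, so $\eta$ extends over the point. Repeating this gives a stable extension.

*Uniqueness.* Let $C_1,C_2$ be stable extensions. Let $C'$ be the limit, as a stable map, of the diagonal $C_K\to C_1\times_RC_2$. Suppose that $C'\to C_1$ contracts a tree of rational curves to a point $o$. We find a component $E$ of this tree of type (U).

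If the tree has no component with $\chi_E=-1$, it is a chain along which $\omega_{\log}$ pulls back. Then $\eta|_E=c\,dw/w$ with $c\in\mathbb C\cup\{\infty\}$ on each of its components.

Otherwise choose $E$ with $\chi_E=-1$. There are two cases.

* If $\eta(o)\ne\infty$, then $\eta$ pulls back to a regular section of $\omega_{\log}$ near $E$. Hence $\eta|_E=0$.
* If $\eta(o)=\infty$, then no zero of $\eta_K$ specializes to $E$. No pole does either, since $E$ carries no marking. Hence $\eta|_E$ is $0$, $\infty$ or $c\,dw$.

By stability of the map, $E$ is not contracted in $C_2$. Its image carries the same differential, and the special points of the image come from those of $E$. So the image has type (U), a contradiction. Thus $C'\cong C_1$, and likewise $C'\cong C_2$. ∎

### 2.3. The virtual class

Over the smooth stack of twisted curves, $\overline{\mathcal R}_h(a;k)$ is a space of sections of a smooth fibration. It therefore has the usual relative perfect obstruction theory [BF], dual to
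$$R\pi_*f^*T_{\mathcal P_C/C}=R\pi_*(L_0\otimes L_\infty).$$
This defines the virtual class.

Let $\psi_i$ be the cotangent class of the coarse curve at $\mathsf x_i$. Let $\mathrm{res}_i:\overline{\mathcal R}_h(a;k)\to\mathbb P^1$ be the value of $\eta$ at $\mathsf x_i$, and put
$$\xi_i=c_1(L_0|_{\mathsf x_i})=\tfrac1r\,\mathrm{res}_i^*[0].$$
Then $\xi_i^2=0$. If $a_i\le r-2$, then $u(\mathsf x_i)=0$ automatically and $\xi_i=0$. If $a_i=r-1$, the factor $\xi_i$ in (2) imposes $u(\mathsf x_i)=0$. It follows that for $A=a+1+rd$,
$$A\,\gamma_A=A!_r\;r^{-d}\,\psi^d\,\xi^{\delta_{a,r-1}}.\tag{4}$$

We have $\deg L_\infty=|k|/\rho$ and $\deg L_0=(|k|+\chi)/r$. By Riemann–Roch, the integral (2) vanishes unless
$$\sum_iA_i=|k|+(r+1)\chi,\qquad A_i=a_i+1+rd_i.\tag{5}$$
This is the dimension constraint predicted in [BCT3]. It also shows that the sign in (2) depends only on the moduli space.

### 2.4. Surfaces with boundary

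This subsection explains the definition and is not used in the proofs.

Let $\Sigma$ be a smooth bordered surface with interior markings $\mathsf x_i$ and boundary markings $\mathsf b_l$. As in [BCT], a *graded $r$-spin structure* consists of two pieces of data.

* A line bundle $S$ with real structure on the double of $\Sigma$, with $S^r\cong\omega\big(-\sum a_i(\mathsf x_i+\bar{\mathsf x}_i)-(r-2)\sum\mathsf b_l\big)$.
* An orientation of the real part of $S$ over $\partial\Sigma\setminus\{\mathsf b_l\}$. It must flip at every $\mathsf b_l$, and positive vectors must have positive $r$-th powers.

A *positive section* is a real meromorphic section of $S$ that has a simple pole at each $\mathsf b_l$, has no other poles, and is positive on $\partial\Sigma\setminus\{\mathsf b_l\}$.

**Proposition 3.** *Let $m\ge1$ and all $k_j\ge1$. Consider graded $r$-spin surfaces with a positive section, having $h$ handles and $k_j$ markings on the $j$-th boundary circle. Up to parallel displacement of the boundary arcs, they correspond bijectively to the points of $\overline{\mathcal R}_h(a;k)$ at which the curve is smooth and $u(\mathsf x_i)=0$ for all $i$.*

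*Proof.* The $r$-th power $\eta$ of a positive section is a differential that is positive along the boundary, has double poles at the $\mathsf b_l$, and is holomorphic elsewhere. Its order is $\equiv a_i\pmod r$ at $\mathsf x_i$ and divisible by $r$ at other interior points. Conversely, such a differential determines $S$, the section and the grading.

In the flat coordinate $\int\eta$, each boundary arc is a complete horizontal line with $\Sigma$ above it. Attach a lower half-plane along each arc. The $j$-th circle becomes an end made of $k_j$ upper and $k_j$ lower half-planes in cyclic order. This is the flat model of a pole of order $k_j+1$ [St, Bo].

Conversely, from such a pole remove $k_j$ lower half-planes whose closures contain no zero or marking. The only choice is the height of each cut. ∎

In genus zero, prescribed polar parts at the $\mathsf b_l$ define a section of the real part of $H^1(S)$, which is dual to the open Witten bundle. It vanishes exactly where a meromorphic section with those polar parts exists. This motivates counting surfaces with sections in place of integrating the Euler class.

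**Examples.** For $a\le r-2$, the space $\overline{\mathcal R}_0(a;a+1)$ consists of the single differential $w^adw$, which has $a+1$ automorphisms. Hence $\langle\tau^a_0\sigma^{a+1}\rangle_0=(a+1)!/(a+1)=a!$. Similarly $w^rdw$ gives $\langle\sigma^{r+1}\rangle_0=-r!$. These are the values found in [BCT].

## 3. Localization

Let $\mathbb C^*$ scale $\eta$, and let $\lambda$ be the tangent weight of the fibre of $P_C$ at $0$. The equivariant class $\xi_i$ restricts to $\lambda/r$ where $\eta(\mathsf x_i)=0$, and to $0$ where $\eta(\mathsf x_i)=\infty$.

Define $\mathcal Z_\lambda$ by (3), using equivariant integrals. By Proposition 2, **its coefficients are polynomials in $\lambda$**, and its value at $\lambda=0$ is $\mathcal Z$. A marking with $k_j=0$ is the same as a marking with insertion $\gamma_0=1$, so we write $p_0=q_0$.

Give $\hbar$ weight $1$, give $q_k$ weight $k$, and give $p_A$ and $\lambda$ weight $0$. A term of $\log\mathcal Z_\lambda$ then has weight $\chi+|k|\ge1$. Fix $W$ and any $\rho>2W$. Identities involving $\mathcal Z_\lambda$ are understood modulo terms of weight greater than $W$.

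Write $\mu=r[\mu]+\langle\mu\rangle$ with $0\le\langle\mu\rangle<r$, and put
$$E_\mu=\frac{(\mu/\lambda)^{[\mu]}}{[\mu]!}.$$

### 3.1. Fixed loci

On a fixed field, a component with $\eta\not\equiv0,\infty$ carries a $\mathbb C^*$-action that rescales $\eta$. It is therefore an *edge*: a $\mathbb P^1$ with $\eta=w^\mu\,dw/w$, where $\mu\ge1$, and with special points in $\{0,\infty\}$.

The maximal connected subcurves with $\eta\equiv0$ or $\eta\equiv\infty$ are the *vertices*. They are stable curves carrying, respectively, an $r$-th root $L_0$ of $\omega_{\log}$ or a $\rho$-th root $L_\infty$ of $\omega_{\log}^{-1}$.

The end $w=0$ of an edge is attached to a vertex, is attached to another edge, is a marking, or is free. A free end requires $\mu\equiv1\pmod r$, and stability then requires $\mu>1$.

By Lemma 1 the degrees of all the edges add up to less than $\rho$. So the end $w=\infty$ is either attached to a vertex or is a marking $\mathsf y_j$ with $k_j=\mu$.

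We apply virtual localization [GP, CKL]. The virtual normal bundle is computed from the normalization sequence, as for orbifold stable maps; see [Liu, §9] for the orbifold gluing factors. The factors from edges and from the locus over $0$ are as follows.

1. An edge contributes $E_\mu/\mu$. It has $\mu$ automorphisms and $H^1(L_0\otimes L_\infty)=0$. The space $H^0(L_0\otimes L_\infty)$ has basis $uv\,w^{-j}$ for $0\le j\le[\mu]$, with weights $j\lambda/\mu$. The vector with $j=0$ cancels the infinitesimal automorphism $w\partial_w$.
2. A free end contributes $\lambda/\mu$, the weight of $\partial_w$.
3. At a marked end $w=0$ we have $\psi=-\lambda/\mu$.
4. A node at the end $w=0$ contributes $r/(\lambda/\mu-\psi)$, where $\psi$ is the cotangent class of the other branch. There is a further factor $\lambda/r$ if $r\mid\mu$.
5. A vertex over $0$ contributes $1/e(R\pi_*L_0)$, where $L_0$ has weight $\lambda/r$.

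Loci with some $\mathsf x_i$ over $\infty$ contribute zero. In that case $a_i=r-1$, so $\gamma_{A_i}$ is divisible by $\xi_i$.

For the vertices over $\infty$ we need only a dimension count.

**Lemma 4.** *Consider a vertex over $\infty$ of genus $h'$, with $n'$ edges of degrees $\mu'$ and $m'$ markings of orders $k'$. Put $\chi'=2h'-2+n'+m'>0$. Then $|\mu'|=|k'|+\chi'$, and the vertex together with its nodes contributes a rational multiple of $\lambda^{-\chi'}$.*

*Proof.* On the vertex, $L_\infty$ has degree $-\chi'/\rho$. Its ages are $k'_j/\rho$ at the markings and $1-\mu'_i/\rho$ at the nodes. The degree minus the sum of the ages is an integer, and equals
$$\frac{|\mu'|-|k'|-\chi'}{\rho}-n' .$$
Both $|\mu'|$ and $|k'|+\chi'$ lie in $[0,\rho)$ by Lemma 1, so they are equal.

Hence $-R\pi_*L_\infty$ has rank $h'-1+n'$. Each node has nontrivial age, so it contributes only a smoothing factor, of degree $-1$. The integral is therefore homogeneous in $\lambda$ of degree
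$$(h'-1+n')-n'-(3h'-3+n'+m')=-\chi'. \qquad∎$$

Let $\log\mathcal B(p,P)$ be the sum of the contributions of the connected pieces over $0$, including their edges. Each piece carries the factor $\hbar^{\deg\omega_{\log}}$. The end $w=\infty$ of an edge of degree $\mu$ is recorded by a variable $P_\mu$ of weight $\mu$.

Summing over graphs gives
$$\mathcal Z_\lambda=\mathsf R\,\mathcal B,\qquad \mathsf Rf=\Big[\exp\Big(\sum_{j\ge1}(\hbar/\lambda)^jD_j\Big)f\Big]_{P_\mu=q_\mu}.\tag{6}$$
By Lemma 4, $D_j$ is a rational linear combination of operators $\prod q_{k'_i}\prod\partial_{P_{\mu'_i}}$ with $|\mu'|=|k'|+j$. Thus $\mathsf R$ preserves weight and acts on each monomial by a finite sum. It equals the substitution $P=q$ up to **strictly negative powers of $\lambda$**.

### 3.2. The series $\mathcal B$

Put $X=ze^{-z^r/\lambda}$, so that $X\partial_X=\frac{\lambda z}{\lambda-rz^r}\partial_z$. Lagrange inversion gives, for $A\ge1$,
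$$\frac{z^A}A=\sum_{b\ge0,\ \mu=A+rb}\frac{(\mu/\lambda)^b}{\mu\,b!}X^\mu,\qquad \log\frac zX=\sum_{\mu\ge1,\ r\mid\mu}\frac{E_\mu}\mu X^\mu.\tag{7}$$
For $1\le j\le r$ let $\zeta_j=\sum_{\mu\ge1,\ \mu\equiv j}E_\mu X^\mu$. By (7),
$$\zeta_j=\frac{\lambda z^j}{\lambda-rz^r}\quad(j<r),\qquad \zeta_r=\frac{rz^r}{\lambda-rz^r}.\tag{8}$$
For $f=\sum f_\mu X^\mu$ write $f[P]=\sum f_\mu P_\mu$, and similarly for series in two variables.

Take the free $\mathbb Q(\lambda)[[\psi]]$-module with basis $e_0,\dots,e_{r-1}$, and define
$$e_{A+r}=\frac{\lambda+A\psi}{r}\,e_A .$$
For $2h-2+n>0$ and $0\le A_i<r$, let $\Omega_{h,n}(\bigotimes\psi^{d_i}e_{A_i})$ be the integral of $\prod\psi_i^{d_i}/e(R\pi_*L_0)$ over the space of $r$-th roots of $\omega_{\log}$ with ages $A_i/r$. Extend it multilinearly.

At a vertex over $0$, the insertion $\gamma_A$ becomes $e_A$. By factors 1 and 4, an edge of degree $\mu$ inserts the coefficient of $X^\mu$ in
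$$\Xi=\sum_{\mu\ge1}X^\mu\,\frac{rE_\mu}{\lambda-\mu\psi}\,e_{r-\langle\mu\rangle}.$$

Finally, put
$$H_{0,1}=\lambda z-\frac r{r+1}z^{r+1},\qquad H_{0,2}=\log\frac{z_1^{-1}-z_2^{-1}}{X_1^{-1}-X_2^{-1}} .$$

**Lemma 5.** *We have*
$$\begin{aligned}\log\mathcal B={}&\sum_{\substack{n\ge1\\2h-2+n>0}}\frac{\hbar^{2h-2+n}}{n!}\,\Omega_{h,n}\Big(\big(\textstyle\sum_{A\ge0}p_Ae_A+\Xi[P]\big)^{\otimes n}\Big)\\&+\frac1\hbar(H_{0,1}-\lambda X)[P]+\frac12H_{0,2}[P,P]+\Big(p_0\log\frac zX+\sum_{A\ge1}p_A\frac{z^A}A\Big)[P].\end{aligned}$$

*Proof.* The first line collects the vertices. There are three other kinds of pieces.

*An edge with a free end* contributes $\lambda E_\mu/\mu^2$. This is the coefficient of $X^\mu$ in $H_{0,1}$, because $X\partial_XH_{0,1}=\lambda z$. Subtracting $\lambda X$ removes the unstable case $\mu=1$.

*Two edges joined at a node*, with $r\mid\mu_1+\mu_2$, contribute $E_{\mu_1}E_{\mu_2}/(\mu_1+\mu_2)$, multiplied by $r/\lambda$ if $r\nmid\mu_1$. These are the coefficients of $H_{0,2}$, because by (8)
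$$(X_1\partial_{X_1}+X_2\partial_{X_2})H_{0,2}=\frac{z_1\zeta_r(z_2)-z_2\zeta_r(z_1)}{z_2-z_1}=\frac r\lambda\sum_{j=1}^{r-1}\zeta_j(z_1)\zeta_{r-j}(z_2)+\zeta_r(z_1)\zeta_r(z_2).$$

*An edge ending at a marking* with insertion $\gamma_A$ has $\mu\equiv A\pmod r$. It contributes
$$\frac{E_\mu}\mu\Big(\frac\lambda\mu\Big)^{[A]}[\mu]([\mu]-1)\cdots([\mu]-[A]+1),$$
which is the corresponding coefficient in (7). ∎

The next lemma shows that edges and markings come from two expansions of one function.

**Lemma 6.** *The coefficient of each $\psi^de_j$, $0\le j<r$, in $\Xi$ is a rational function of $z$. The expansion of $\Xi$ at $z=\infty$ is $-\sum_{A\ge0}z^{-A}e_A$.*

*Proof.* By definition, $(\lambda-\psi X\partial_X)\Xi=r\sum_{j<r}\zeta_je_{r-j}+r\zeta_re_r$. Using (8) and $e_r=\frac\lambda re_0$, this becomes
$$(\lambda-rz^r-\psi z\partial_z)\,\Xi=r\sum_{j=1}^rz^je_{r-j}.$$
This equation determines $\Xi$ recursively in powers of $\psi$, with rational coefficients. The series $-\sum z^{-A}e_A$ also solves it, since $(\lambda+A\psi)e_A=re_{A+r}$ makes the sum telescope. ∎

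## 4. A determinant formula for the vertices over zero

Put
$$\Theta(z_1,\dots,z_\ell)=\exp\sum_{\substack{n\ge1\\2h-2+n>0}}\frac{\hbar^{2h-2+n}}{n!}\,\Omega_{h,n}\Big(\big(\textstyle\sum_i\Xi(z_i)\big)^{\otimes n}\Big).$$
By Lemma 6, its coefficients in $\hbar$ are rational functions. We also write
$$\Delta(z_1,\dots,z_\ell)=\det(z_i^{-j})_{i,j\le\ell},\qquad \beta=1/\lambda,\qquad \delta=\hbar/\lambda .$$

### 4.1. Zvonkine's formula

Let $s_\nu(P)$ be the Schur functions in the power sums $P_\mu$. Set
$$\tau^H=\sum_\nu\frac{\dim\nu}{|\nu|!\,\delta^{|\nu|}}\,s_\nu(P)\exp\Big(\frac{\beta\delta^r}{r+1}\sum_{i\ge1}\big[(\nu_i-i+\tfrac12)^{r+1}-(\tfrac12-i)^{r+1}\big]\Big).$$
The connected Hurwitz numbers with completed $(r+1)$-cycles are defined by
$$\log\tau^H=\sum\frac{\delta^{2h-2+n}\beta^b}{n!}\,\mathrm{Hur}_{h;\mu}\,P_{\mu_1}\cdots P_{\mu_n},\qquad rb=2h-2+n+|\mu| .$$

**Theorem** ([DKPS], the case $q=1$). *For $2h-2+n>0$,*
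$$\mathrm{Hur}_{h;\mu}=r^{2h-2+n+b}\prod_i\frac{(\mu_i/r)^{[\mu_i]}}{[\mu_i]!}\int\frac{c(-R\pi_*S)}{\prod_i(1-\mu_i\psi_i/r)} .$$
*The integral is over the compactified space of $r$-th roots $S$ of $\omega_{\log}\big(-\sum(r-\langle\mu_i\rangle)\mathsf x_i\big)$.*

The insertion $\bigotimes e_{r-\langle\mu_i\rangle}$ in $\Omega_{h,n}$ corresponds to the class $\sum_j(\lambda/r)^{\mathrm{rk}-j}c_j(-R\pi_*S)$. Here $\mathrm{rk}=h-1+n+\sum[\mu_i]-b$, and the dimension is $3h-3+n$. Collecting powers of $\lambda/r$ gives
$$\Omega_{h,n}\big(\Xi(z_1)\otimes\dots\otimes\Xi(z_n)\big)=\sum_\mu\lambda^{-(2h-2+n+b)}\,\mathrm{Hur}_{h;\mu}\prod_iX_i^{\mu_i}.\tag{9}$$
So, at $P_\mu=\sum_iX_i^\mu$, the series $\log\Theta$ is the part of $\log\tau^H$ with positive powers of $\delta$.

### 4.2. Laplace expansions

We have $G_V=1+O(\hbar)$. The coefficient of $\hbar^j$ is a differential operator of order at most $2j$, with coefficients polynomial in $1/V''$ and the higher derivatives of $V$. The expression
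$$(-V''(z))^{-1/2}\,e^{(V(z)-zV'(z))/\hbar}\,G_Vf$$
is the Laplace expansion at $y=z$ of $\int f(y)\,e^{(V(y)-yV'(z))/\hbar}\,dy/\sqrt{2\pi\hbar}$.

Such expansions obey integration by parts and differentiation under the integral sign. These rules are universal identities in the derivatives of $f$ and $V$, so they hold formally. In particular,
$$G\big[(\hbar\partial_z+z^r)f\big]=z^r\,Gf.\tag{10}$$

Put $U=-\lambda(z\log z-z)$ and $V_\lambda=U+z^{r+1}/(r+1)$, and write $G_\lambda=G_{V_\lambda}$. Since $V_\lambda''=(rz^r-\lambda)/z$, the coefficients of $G_\lambda^{\pm1}$ are rational in $z$. **Their expansions at $z=\infty$ have coefficients in $\mathbb Q[\lambda]$.** At $\lambda=0$ we recover $G$.

Define $g_j=G_U^{-1}(z^{-j})$. By homogeneity,
$$g_j\in z^{-j}\Big(1+\frac\hbar{\lambda z}\,\mathbb Q\Big[\Big[\frac\hbar{\lambda z}\Big]\Big]\Big).\tag{11}$$
Also define
$$\varphi_j(X)=\exp\Big(\frac{\beta\,(\delta X\partial_X)^{r+1}}{(r+1)\delta}\Big)\big(X^{\frac12-j}e^{X/\delta}\big).$$

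**Lemma 7.** *As power series in $\beta$ at fixed $X$ and $\delta$,*
$$\varphi_j=e^{H_{0,1}/\hbar}\,(X\partial_Xz)^{1/2}\,G_\lambda g_j .$$

*Proof.* Let $I(f)$ be the right side with $f$ in place of $g_j$. Since $V_\lambda'(z)=-\lambda\log X$, it is the Laplace expansion of
$$\int f(y)\,\exp\Big(\frac1\delta\Big(\frac{\beta y^{r+1}}{r+1}-y\log y+y\Big)\Big)X^{y/\delta}\,\frac{dy}{\sqrt{2\pi\delta}} .$$
The operator $\delta X\partial_X$ multiplies the integrand by $y$. By (11), $g_j$ does not depend on $\beta$ at fixed $\delta$. Therefore
$$\delta\,\partial_\beta I(g_j)=\frac{(\delta X\partial_X)^{r+1}}{r+1}I(g_j).$$
At $\beta=0$ we have $z=X$ and $G_\lambda=G_U$, so $I(g_j)=X^{1/2-j}e^{X/\delta}$. The series $\varphi_j$ satisfies the same equation and initial condition. ∎

**Proposition 8.** *Put $c_\ell=\exp\big(-\frac{\beta\delta^r}{r+1}\sum_{j\le\ell}(\frac12-j)^{r+1}\big)$. In each order of $\hbar$ we have the identity of rational functions*
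$$\Delta(z_1,\dots,z_\ell)\,\Theta(z_1,\dots,z_\ell)=c_\ell\det\big(G_\lambda g_j(z_i)\big)_{i,j\le\ell}.$$

*Proof.* Put $P_\mu=\sum_{i\le\ell}X_i^\mu$. The bialternant formula for $s_\nu$ gives
$$\det\big(X_i^{\frac12-j}e^{X_i/\delta}\big)=\sum_\nu\frac{\dim\nu}{|\nu|!\,\delta^{|\nu|}}\det\big(X_i^{\nu_j+\frac12-j}\big),$$
where $\nu$ has at most $\ell$ parts. Apply the operator defining $\varphi_j$ in every variable. Each determinant on the right is an eigenvector, and we obtain
$$\tau^H\det\big(X_i^{\frac12-j}\big)=c_\ell\det\big(\varphi_j(X_i)\big).$$

Vandermonde's formula gives
$$\det\big(X_i^{\frac12-j}\big)\exp\Big(\frac12\sum_{i,i'}H_{0,2}(z_i,z_{i'})\Big)=\Delta(z)\prod_i(X_i\partial_{X_i}z_i)^{1/2}.\tag{12}$$
Combining these two formulas with Lemma 7,
$$\tau^H=\exp\Big(\frac1\hbar\sum_iH_{0,1}(z_i)+\frac12\sum_{i,i'}H_{0,2}(z_i,z_{i'})\Big)\cdot\frac{c_\ell\det(G_\lambda g_j(z_i))}{\Delta(z)} .$$
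At fixed $\beta$, the exponent contains only $\delta^{-1}$ and $\delta^0$, and the last factor is $1+O(\delta)$. By (9), the last factor is $\Theta$. So the two rational functions have the same expansion at $z=0$, and they are equal. ∎

## 5. Proof of Theorem B

Apply Proposition 8 to $\ell=M+M'$ variables $z_1,\dots,z_M,w_1,\dots,w_{M'}$. Expand in the $z_i$ at $\infty$ and in the $w_l$ at $0$. Write $X_l=X(w_l)$ and substitute
$$p_A=-\sum_{i=1}^Mz_i^{-A}\quad(A\ge0),\qquad P_\mu=\sum_{l=1}^{M'}X_l^\mu .\tag{13}$$
In particular $q_0=p_0=-M$. By Lemmas 5 and 6,
$$\mathcal B=\Theta(z,w)\,\exp\Big(\frac1\hbar\sum_l\big(H_{0,1}(w_l)-\lambda X_l\big)+\frac12\sum_{l,l'}H_{0,2}(w_l,w_{l'})\Big)\prod_{i,l}X_l\,(w_l^{-1}-z_i^{-1}).$$

We have $\Delta(z,w)=\Delta(z)\Delta(w)\prod_{i,l}(w_l^{-1}-z_i^{-1})$. Using (12) for the $w_l$, then Proposition 8 and Lemma 7, we obtain
$$\Delta(z)\,\det\big(X_l^{\frac12-M-j}\big)_{l,j\le M'}\;\mathcal B=c_\ell\det\begin{pmatrix}G_\lambda g_j(z_i)\\ \widetilde\varphi_j(X_l)\end{pmatrix}_{j\le\ell},\tag{14}$$
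where
$$\widetilde\varphi_j=e^{-X/\delta}\varphi_j=\exp\Big(\frac{(X+\lambda^{-1}\hbar X\partial_X)^{r+1}}{(r+1)\hbar}\Big)X^{\frac12-j}.\tag{15}$$
Give $X_l$ weight $1$. The operator in the exponent of (15) has weight $r>0$. Thus these series have finitely many terms of each weight and each degree in the $z_i^{-1}$, and their coefficients are Laurent polynomials in $\lambda$.

For a series $f$ in the $p_A$, define
$$\mathsf Tf=(G_\lambda^{-1})^{\otimes M}\big(\Delta(z)\,f\big),$$
where the $p_A$ are specialized by (13) and one copy of $G_\lambda^{-1}$ acts on each $z_i$. The operator $\mathsf T$ preserves polynomiality in $\lambda$ and does not lower weight. It commutes with $\mathsf R$, which acts on the other variables.

Apply $(G_\lambda^{-1})^{\otimes M}$ to (14). On the right, each $G_\lambda g_j(z_i)$ becomes $g_j(z_i)$. By (11) and (15), the result contains no positive power of $\lambda$. Its $\lambda^0$ term is obtained by the replacements
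$$c_\ell\to1,\qquad g_j\to z^{-j},\qquad \widetilde\varphi_j\to X^{\frac12-j}e^{X^{r+1}/((r+1)\hbar)} .$$
This leaves a Vandermonde determinant. Since $M'$ is arbitrary, we conclude that
$$\mathsf T\mathcal B=Y(P)+O(\lambda^{-1}),\qquad Y(P)=\Delta(z)\exp\Big(\frac{P_{r+1}}{(r+1)\hbar}-\sum_{i}\sum_{k\ge1}\frac{P_kz_i^{-k}}k\Big).$$

By (6),
$$\mathsf T\mathcal Z_\lambda=\mathsf R\,\mathsf T\mathcal B=Y(q)+O(\lambda^{-1}).$$
The left side is polynomial in $\lambda$. **Hence $\mathsf T\mathcal Z_\lambda=Y(q)$.** The integrals over $\infty$, and with them the integer $\rho$, have dropped out. The truncation weight $W$ was arbitrary.

Now apply $G_\lambda^{\otimes M}$ and set $\lambda=0$:
$$\Delta(z)\,\mathcal Z=e^{\frac{q_{r+1}}{(r+1)\hbar}}\det\Big(G\big[z^{-j}e^{-\sum_{k\ge1}q_kz^{-k}/k}\big](z_i)\Big)_{i,j\le M}.$$
After reversing the order of the columns on both sides, this is Theorem B for $q_0=-M$.

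It remains to remove the restriction on $q_0$. We have $f_j=z^{j-1}(1+O(z^{-1}))$, with coefficients polynomial in $q_0$. The ratios $\det f_j(z_i)/\det z_i^{j-1}$ are compatible under $z_M\to\infty$. They are therefore specializations of one power series in $p_1,p_2,\dots$, with coefficients polynomial in $q_0$.

Put $\deg p_A=A$. The degree $d$ part of a series in the $p_A$ is determined by its specialization to any $M\ge d$ variables. So the degree $d$ parts of the two sides of Theorem B agree at $q_0=-M$ for every $M\ge d$. In each weight both are polynomials in $q_0$, so they agree identically. ∎

## 6. Proofs of Theorems A and C

Put $\mathsf t_A=p_A/A$ and $\partial=\partial/\partial\mathsf t_1$. We take coefficients in $\mathbb K=\mathbb C(\hbar)$, with parameters adjoined as needed.

We use the following standard facts on the KP hierarchy [SW, Di, Ko]. Let $\mathcal W$ be the span of series $f_j=z^{j-1}(1+O(z^{-1}))$, $j\ge1$.

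* The series $\tau(\mathsf t)$ whose specializations at $p_A=-\sum z_i^{-A}$ are $\det f_j(z_i)/\det z_i^{j-1}$ is a KP tau-function.
* Its Baker function is $\Psi=e^{\sum\mathsf t_Az^A}\,\tau(\mathsf t_A-z^{-A}/A)/\tau(\mathsf t)$. This is the unique series of the form $e^{\sum\mathsf t_Az^A}(1+O(z^{-1}))$ whose Taylor coefficients in $\mathsf t$ lie in $\mathcal W$. It determines $\tau$ up to a factor independent of $\mathsf t$.
* If $z^r\mathcal W\subset\mathcal W$, then $\mathsf L\Psi=z^r\Psi$ for a unique operator $\mathsf L=\partial^r+\sum_{i\le r-2}u_i\partial^i$. Moreover $\partial_{\mathsf t_A}\mathsf L=[(\mathsf L^{A/r})_+,\mathsf L]$ and $\partial_{\mathsf t_A}\Psi=(\mathsf L^{A/r})_+\Psi$.

For an integer $N\ge0$, let $\mathcal Z_{N,c}$ be $\mathcal Z$ evaluated at $q_k=Nc^k$ for all $k\ge0$. By Theorem B,
$$\mathcal Z_{N,c}=e^{\frac{Nc^{r+1}}{(r+1)\hbar}}\,\tau_{N,c},$$
where $\tau_{N,c}$ is the tau-function of
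$$\mathcal W_{N,c}=z^{-N}G\big[(z-c)^N\,\mathbb K[z]\big].$$

### Proof of Theorem A

**Step 1: the Lax operator.** Let $\mathcal W=G[\mathbb K[z]]$, with tau-function $\tau=\mathcal Z|_{q=0}$ and Baker function $\Psi$. By (10), $z^r\mathcal W\subset\mathcal W$.

The coefficient of $\hbar^j$ in $e^{-\mathsf t_1z}G[e^{\mathsf t_1z}]$ is a combination of the monomials $\mathsf t_1^lz^{l-j(r+1)}$ with $l\le2j$. For $j\ge1$ their exponents of $z$ are negative, since $r\ge2$. By uniqueness,
$$\Psi|_{\mathsf t_{\ge2}=0}=G[e^{\mathsf t_1z}].$$
Then (10) gives $\mathsf L|_{\mathsf t_{\ge2}=0}=\partial^r+\hbar\mathsf t_1$.

Put
$$\hbar=r\varepsilon,\qquad \mathsf t_A=T_A/\varepsilon .$$
Then $\varepsilon^{-r}\mathsf L$ is the operator $L$ of §1.1. The equations for $\Phi$ become
$$\partial_{\mathsf t_A}\Phi=(\mathsf L^{A/r})_+\Phi.\tag{16}$$

**Step 2: the boundary contribution solves (16).** Define a linear functional on $\mathcal W$ by $\mathrm{ev}_c(Gf)=f(c)$. Applying it to the Taylor coefficients of $\Psi$ gives a solution $\mathrm{ev}_c\Psi$ of (16). This solution equals $e^{c\mathsf t_1}$ at $\mathsf t_{\ge2}=0$.

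Use the monic basis $b_0=1$ and $b_j=(z-c)z^{j-1}$, $j\ge 1$, of $\mathbb K[z]$. At $p_A=-\sum_{i=1}^Mz_i^{-A}$, and with $z_0=z$, the determinant formula in $M+1$ variables gives
$$\tau\,\Psi=\frac{\det\big(Gb_j(z_i)\big)_{0\le i,j\le M}}{z_1\cdots z_M\,\det(z_i^{j-1})_{1\le i,j\le M}} .$$
Applying $\mathrm{ev}_c$ in the variable $z$ turns the row $i=0$ into $(1,0,\dots,0)$. What remains is the determinant defining $\tau_{1,c}$. Hence $\tau_{1,c}/\tau=\mathrm{ev}_c\Psi$.

So $\mathcal Z_{1,c}/\tau$ solves (16), and its value at $\mathsf t_{\ge2}=0$ is
$$\exp\Big(c\,\mathsf t_1+\frac{c^{r+1}}{(r+1)\hbar}\Big).\tag{17}$$

**Step 3: comparison with $\Phi$.** The operator $\mathsf L$ does not depend on $\mathsf t_r$. When only $\mathsf t_1$ and $\mathsf t_r$ are nonzero, (16) gives $\partial_{\mathsf t_r}\Phi=(\partial^r+\hbar\mathsf t_1)\Phi$. Its solution is
$$\Phi=\exp\Big(\hbar\,\mathsf t_1\mathsf t_r+\frac{\hbar^r\mathsf t_r^{r+1}}{r+1}\Big).$$
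Thus $\Phi|_{\mathsf t_r\mapsto\mathsf t_r+c/\hbar}$ also solves (16) with initial value (17). A solution is determined by its initial value, so
$$\log\mathcal Z_{1,c}-\log\mathcal Z|_{q=0}=\log\Phi\big|_{T_r\mapsto T_r+c/r}.\tag{18}$$

**Step 4: normalization.** The left side of (18) consists of the terms in the exponent of (3) with $m\ge1$. For $g=2h+m-1$ we have $\chi=g-1+n$ and
$$\hbar^\chi\prod_i p_{A_i}=\varepsilon^{g-1}r^\chi\prod_i A_iT_{A_i}.$$

Take the coefficient of $\varepsilon^{g-1}$ in (18) and make the substitution (1). The shift by $s$ in (1) corresponds to $c=(-r)^{3/(2(r+1))}s$. By (4) and (5), the integral in (2) then appears in $\widetilde\phi_g$ multiplied by $s^{|k|}\prod t^{a_i}_{d_i}/(n!\,m!)$ and by
$$(-r)^{\frac{g-1}2}\,r^\chi\,\prod_i\Big(r^{-d_i}(-r)^{d_i+\frac12}\Big)\,(-r)^{-\frac{3(\sum A_i-|k|)}{2(r+1)}}=(-1)^{\sum d_i}\,r^\chi(-r)^{-\chi}=(-1)^{\chi+\sum d_i}.$$
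This is the sign in (2). Hence $\widetilde\phi_g=F_g$. ∎

### Proof of Theorem C

Work with power series in $c$. Exponentiating (10) gives
$$e^{-cz^r/\hbar}\,Gf=G\Big[e^{\frac{(z-c)^{r+1}-z^{r+1}}{(r+1)\hbar}}f(z-c)\Big].$$
The exponential on the right is a unit in $\mathbb K[z][[c]]$. Hence $\mathcal W_{N,c}=e^{-cz^r/\hbar}\,\mathcal W_{N,0}$, after completing in $c$.

By uniqueness of the Baker function,
$$\Psi_{N,c}=e^{-cz^r/\hbar}\,\Psi_{N,0}\big|_{\mathsf t_r\mapsto\mathsf t_r+c/\hbar}.$$
So $\log\mathcal Z_{N,c}-\log\mathcal Z_{N,0}|_{\mathsf t_r\mapsto\mathsf t_r+c/\hbar}$ does not depend on $\mathsf t$.

The coefficients of this difference are polynomial in $N$. Taking the coefficient of $N^m\varepsilon^{2h+m-2}$ and rescaling as in Step 4 proves Theorem C up to terms independent of $t$.

By (5), such a term on either side is a multiple of $s^{(r+1)(2-2h-m)}$, with positive exponent. Since $m\ge1$, this forces $(h,m)=(0,1)$. In that case $F_{0,1}=\widetilde\phi_0$ by Theorem A, and the identity is immediate from (1). ∎
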